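\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notations}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathrm M}
\newcommand{\I}{\mathrm I}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\fr}{\mathfrak}

\begin{document}

\title{Pointwise equidistribution of smooth expanding curves in homogeneous spaces and Diophantine approximation for matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a simple Lie group $H$ act on a homogeneous space $G/\Gamma$ of finite volume, let $a(t)$ be a diagonal flow in $H$, and let $\varphi$ be a smooth nondegenerate curve or submanifold of $H$. For every sequence of times $t_i$ with gaps bounded below, we prove that $a(t_i)\varphi(s)x$ equidistributes in $\overline{Hx}$ for almost every $s$. The lattice and the flow are arbitrary. It follows that Dirichlet's Theorem cannot be improved at almost any point of a smooth nondegenerate manifold of matrices. For analytic curves of matrices, we find the limit distribution assuming only that the curve lies in no constraining pencil.
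\end{abstract}

\maketitle

\section{Introduction}

\subsection{Improving Dirichlet's Theorem on submanifolds}
Fix positive integers $m,n$ and put $d=m+n$. For $\Phi\in\M(m\times n,\R)$, $0<\mu\le1$ and $N\ge1$, consider the system
\begin{equation}\label{eq:dir}
0<\|\mathbf p\|_\infty\le\mu N^m,\qquad \|\Phi\mathbf p-\mathbf q\|_\infty\le\mu N^{-n},\qquad \mathbf p\in\Z^n,\ \mathbf q\in\Z^m.
\end{equation}
By Dirichlet's Theorem it has a solution when $\mu=1$. The matrix $\Phi$ is \emph{$DT$-improvable} if, for some $\mu<1$, it has a solution for all large $N$.

Davenport and Schmidt \cite{DS} showed that improvability is a null phenomenon, and Kleinbock and Weiss \cite{KW} studied it on submanifolds by dynamical methods. For $m=1$, Shah \cite{Sh09} proved that almost no point of an analytic curve is improvable, unless the curve lies in an affine hyperplane. Lei Yang \cite{LY} reached this conclusion for analytic curves $\varphi$ of square matrices under two conditions: (A.1) $\varphi'$ is invertible somewhere, and (A.2) for some $s_0$, the matrices $(\varphi(s)-\varphi(s_0))^{-1}$ lie in no proper affine subspace. Shah and Lei Yang \cite{SLY} treated rectangular matrices. Pengyu Yang \cite{PY} then showed that an analytic curve need only avoid the following two families.

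\begin{itemize}
\item For a subspace $0\ne E\subsetneq\R^d$, the \emph{pencil} $\{\Phi:\dim[\I_m,\Phi]E\le r\}$ of \cite{ABRS} is \emph{constraining} if $r<\frac md\dim E$, and \emph{weakly constraining} if $r\le\frac md\dim E$. The first family consists of the weakly constraining pencils.
\item Let $h\in\SL(d,\R)$, and let $F\subsetneq\SL(d,\R)$ be a connected semisimple subgroup containing all the matrices $\mathrm{diag}(e^{nt}\I_m,e^{-mt}\I_n)$. We call the Zariski closure of $\{\Phi:\ker[\I_m,\Phi]\in hF(0\oplus\R^n)\}$ a \emph{flag subvariety}.
\end{itemize}

For maps that are not analytic, the conclusion was known, as far as we are aware, only when $\min(m,n)=1$, by work of Shah and Pengyu Yang \cite{SY1,SY2}. We prove it for all $m,n$, in a stronger form. A smooth function is \emph{flat} at $s$ if its Taylor series at $s$ is zero. A map $\varphi$ has \emph{infinite contact} at $s$ with an algebraic set if $f\circ\varphi$ is flat at $s$ for every polynomial $f$ vanishing on that set.

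\begin{theorem}\label{thm:dir}
Let $\Omega\subset\R^q$ be open and let $\varphi:\Omega\to\M(m\times n,\R)$ be $C^\infty$. Suppose that at almost every point, $\varphi$ has infinite contact with no weakly constraining pencil and no flag subvariety. Then $\varphi(s)$ is not $DT$-improvable for almost every $s$.

More precisely, let $\inf_iN_{i+1}/N_i>1$. For almost every $s$ and every $\mu<1$, the set of $i$ for which \eqref{eq:dir} has no solution with $\Phi=\varphi(s)$ and $N=N_i$ has a positive density, which depends only on $d$ and $\mu$.
\end{theorem}

\subsection{Pointwise equidistribution on homogeneous spaces}
The link with dynamics comes from
\begin{equation}\label{eq:mat}
H=\SL(d,\R),\qquad a(t)=\begin{bmatrix}e^{nt}\I_m&\\&e^{-mt}\I_n\end{bmatrix},\qquad u(\Phi)=\begin{bmatrix}\I_m&\Phi\\&\I_n\end{bmatrix}.
\end{equation}
Let $K_\mu$ be the set of unimodular lattices with no nonzero point in $[-\mu,\mu]^d$. For $\mu<1$, the system \eqref{eq:dir} has no solution exactly when $a(\log N)u(\Phi)\Z^d\in K_\mu$.

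More generally, let $H$ be a connected noncompact simple linear Lie group, and let $A=\{a(t)\}$ be a nontrivial $\R$-diagonalizable one-parameter subgroup. A finite dimensional representation of $H$ splits as $V=V^+\oplus V^0\oplus V^-$ according to the signs of the weights of $A$. We write $v=v^++v^0+v^-$ and $V^{-0}=V^-\oplus V^0$.

\begin{definition}\label{def:nd}
A smooth map $\varphi:\Omega\to H$ is \emph{nondegenerate} at $s$ if $(\varphi(\cdot)v)^+$ is not flat at $s$, for every representation $V$ and every $v\in V$ not fixed by $H$.
\end{definition}

For an analytic curve this says that $\varphi(\Omega)v\subset V^{-0}$ only when $v$ is fixed. This is the property derived from (A.1) and (A.2) in \cite[Section 4]{LY}. In the setting \eqref{eq:mat}, nondegeneracy is the hypothesis of Theorem \ref{thm:dir} (Proposition \ref{prop:geom}).

Call a sequence $(t_i)$ \emph{separated} if $\inf_i(t_{i+1}-t_i)>0$. Our main result is the following.

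\begin{theorem}\label{thm:main}
Let $\Gamma$ be a lattice in a Lie group $G$, let $H$ act on $G/\Gamma$ through a homomorphism $H\to G$, and suppose that $Hx$ is dense. Let $\varphi:\Omega\to H$ be $C^\infty$ and nondegenerate almost everywhere, and let $(t_i)$ be separated. Then for almost every $s\in\Omega$,
\[
\lim_{M\to\infty}\frac1M\sum_{i=1}^Mf(a(t_i)\varphi(s)x)=\int f\,d\mu_G\qquad\text{for all }f\in C_c(G/\Gamma),
\]
where $\mu_G$ is the invariant probability measure.
\end{theorem}

\begin{remark}$\quad$
\par 1. If $|\Omega|<\infty$, it follows that $\frac1{|\Omega|}\int_\Omega f(a(t)\varphi(s)x)\,ds\to\int f\,d\mu_G$. Otherwise the left side has another limit along some separated sequence, which contradicts dominated convergence. So the theorem contains the main theorem of \cite{LY} and extends it to smooth maps.
\par 2. Taking $t_i=i$ and the test function $\int_0^1f(a(t)\,\cdot)\,dt$, we see that almost every $\varphi(s)x$ is Birkhoff generic. Solan and Wieser \cite{SW} proved this for analytic curves, the flow \eqref{eq:mat} and the space $\SL(d,\R)/\SL(d,\Z)$. They asked for extensions to non-abelian horospheres, to smooth curves, to arbitrary $G/\Gamma$, and to sparse sequences of times. Theorem \ref{thm:main} gives all four. For earlier pointwise results see Chaika and Eskin \cite{CE}, Shi \cite{Shi} and Khalil \cite{Kh}.
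\end{remark}

\subsection{Curves outside constraining pencils}
For analytic curves of matrices, nondegeneracy can be dropped.

\begin{theorem}\label{thm:pencil}
In the setting \eqref{eq:mat}, let $\varphi:I=[a,b]\to\M(m\times n,\R)$ be an analytic curve contained in no constraining pencil. There are a subgroup $F\subset H$ generated by unipotent one-parameter subgroups, and elements $h(s)\in H$ defined for all but finitely many $s$, with the following property.

Let $H$ act on $G/\Gamma$ as above, let $x$ be any point, and let $\nu$ be the homogeneous probability measure on $\overline{Fx}$. If $(t_i)$ is separated, then for almost every $s$ the sequence $a(t_i)u(\varphi(s))x$ is equidistributed with respect to $h(s)\nu$. Moreover, the set of limit points of $a(t)u(\varphi(s))x$ as $t\to+\infty$ is $h(s)\overline{Fx}$.
\end{theorem}

\begin{remark}$\quad$
\par 1. Thus, for almost every $s$, the matrix $\varphi(s)$ is $DT$-improvable if and only if $h(s)\overline{F\Z^d}$ misses $\bigcap_{\mu<1}K_\mu$. This can happen under (A.1), by Proposition \ref{prop:ex}.
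\par 2. For analytic curves of matrices, the hypotheses of Theorems \ref{thm:main} and \ref{thm:pencil} are necessary if $G/\Gamma$ and $x$ are to be arbitrary (Proposition \ref{prop:nec}). Inside a constraining pencil the answer depends on Diophantine properties, see \cite{SY3}, and we do not treat that case. We also obtain no rate of convergence, and we do not determine the least smoothness needed.
\end{remark}

Several ideas are borrowed. Replacing a smooth curve by polynomials on shrinking intervals comes from \cite{Sh09b,SY1}. Controlling long intervals by quantitative non-divergence, and short ones by a martingale, is the strategy of \cite{SW}. The use of invariant theory in Theorem \ref{thm:pencil} follows \cite{PY}. The main new ingredient is Section \ref{sec:thin}, which estimates the long intervals for all flows and all lattices.

The plan is as follows.
\begin{enumerate}
\item Section \ref{sec:loc} states a common form of the two dynamical theorems, and treats unipotent invariance and non-divergence.
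\item Section \ref{sec:thin} shows that vectors rarely stay bounded on long intervals.
\item Section \ref{sec:rat} deduces from Ratner's theorem that very short arcs equidistribute.
\item Section \ref{sec:end} finishes the proofs, and the appendix discusses the hypotheses.
\end{enumerate}

\begin{notation}
Gothic letters denote Lie algebras, and $V^F$ is the space of $F$-fixed vectors. Representations carry Euclidean norms for which the weight spaces of $A$ are orthogonal. Discrete sets are understood to be closed. Constants in $O(\cdot)$ and $\ll$ may depend on the fixed data, but not on times, points, intervals or vectors. We write $\mathcal D(\delta)$ for the partition of $[0,1)$ into dyadic intervals whose length is in $[\delta,2\delta)$.
\end{notation}

\section{Unipotent invariance and non-divergence on short arcs}\label{sec:loc}

\subsection{Preliminaries}
Put $\fr u=\fr h^+$ and $P=\{p\in H:\lim_{t\to+\infty}a(t)pa(-t)\text{ exists}\}$. Then $P\exp\fr u$ is open in $H$, and $P$ preserves every $V^{-0}$.

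We fix the following setting until the end of the proof of Theorem \ref{thm:core}. Let $F\subset H$ be a subgroup that contains $A$ and is generated by unipotent one-parameter subgroups. If $H$ has real rank one, assume $F=H$. A \emph{module} is a representation of $F$ that is a subquotient of a representation of $H$. For $v$ in a module $V$, put $|v|_F=\mathrm{dist}(v,V^F)$.

Let $\varphi$ be a smooth map from a neighbourhood of $[0,1]$ to $\exp(\fr u\cap\fr f)$, and put $g_t(s)=a(t)\varphi(s)$. Decompose $\varphi'\varphi^{-1}=\sum_{\lambda>0}\theta_\lambda$ into weight components. Let $\Sigma\subset(0,1)$ be compact, let $\rho>0$, and put $Y=\theta_\rho$. We assume the following at every $s\in\Sigma$.
\begin{enumerate}[label=\textbf{B.\arabic*}]
\item\label{B1} The functions $\theta_\lambda$ with $\lambda>\rho$ are flat at $s$, and $Y(s)$ lies in no proper ideal of $\fr f$.
\item\label{B2} For every module $V$ and every $v\in V\setminus V^F$, the function $(\varphi(\cdot)v)^+$ is not flat at $s$.
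\end{enumerate}

\begin{theorem}\label{thm:core}
Let $x\in G/\Gamma$ be arbitrary and let $(t_i)$ be separated. For almost every $s\in\Sigma$, the sequence $g_{t_i}(s)x$ is equidistributed with respect to the homogeneous measure on $\overline{Fx}$.
\end{theorem}

The proof uses \ref{B2} only for modules whose dimension is bounded in terms of the space $\overline{Hx}$.

Conjugating $\Gamma$, we take $x=e\Gamma$. By Ratner's orbit closure theorem \cite{Ra2}, we have $\overline{Hx}=G_H/\Gamma_H$ and $\overline{Fx}=G_F/\Gamma_F$ for closed connected subgroups $G_F\subset G_H$ and lattices in them. From now on we write $G,\Gamma$ for $G_F,\Gamma_F$, so that $F\Gamma$ is dense in $G$.

\begin{lemma}\label{lem:fix}
Let $v$ be an $F$-fixed vector in a representation of $G$. If $\Gamma v$ is discrete, then $G$ fixes $v$.
\end{lemma}
\begin{proof}
The connected set $Gv$ lies in $\overline{\Gamma Fv}=\Gamma v$.
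\end{proof}

By an \emph{arithmetic space} we mean $G'/\Gamma'$, where $G'$ is the identity component of the real points of a semisimple $\Q$-subgroup of some $\SL_N$, and $\Gamma'$ has finite index in $G'\cap\SL(N,\Z)$. The next lemma collects standard structure theory.

\begin{lemma}\label{lem:str}
\textup{(a)} The nilradical $Q$ of $G$ meets $\Gamma$ in a cocompact lattice of $Q$.

\textup{(b)} There is a surjection $\varpi:G_H\to G_0\times\dots\times G_k$ with amenable kernel that induces a proper map of $G_H/\Gamma_H$ onto a product of finite volume spaces $G_j/\Gamma_j$. Here $G_0/\Gamma_0$ is the image of an arithmetic space $G'/\Gamma'$ under a proper $H$-equivariant map, and $G_1,\dots,G_k$ are simple of real rank one. If $H$ has real rank at least two, then $k=0$.
\end{lemma}
\begin{proof}
By Borel density, the Zariski closure of $\Ad\,\Gamma$ contains the image of every $\Ad$-unipotent one-parameter subgroup (see \cite[\S2]{Sh91}). It therefore contains $\Ad(F\Gamma)$, and hence $\Ad\,G$. Consider the closure of the image of $\Gamma$ in $G/\mathrm{Rad}\,G$. Its identity component is solvable by Auslander's theorem \cite[8.24]{Rag}, and normal by Zariski density, so it is trivial. Thus $\Gamma$ meets $\mathrm{Rad}\,G$ in a lattice. That lattice is cocompact, and (a) follows, by Mostow's theorems \cite[3.1, 3.3]{Rag}.

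The same applies to $G_H$. Divide $G_H$ by its radical, then by the compact factors and the centre. The image of $\Gamma_H$ is a lattice, which has finite index in a product of irreducible lattices \cite[5.17, 5.22]{Rag}. Each of these steps induces a proper map. Let $G_0$ be the product of the factors carrying the irreducible lattices of higher rank. By Margulis' arithmeticity theorem \cite[Chapter IX]{Ma}, there is an arithmetic space with $G'=G_0\times C$, where $C$ is compact and $\Gamma'$ projects into $\Gamma_0$. Finally, $H$ has a dense orbit in each $G_j/\Gamma_j$. So $\fr h$ embeds in $\fr g_j$ for $j\ge1$, which forces $H$ to have rank one if $k\ge1$.
\end{proof}

\subsection{Polynomial approximation and unipotent invariance}
A \emph{polynomial arc} of degree $\kappa$ is a map $\Theta(s)=a(t)\exp T(s)$, where $T:\R\to\fr u\cap\fr f$ is a polynomial of degree at most $\kappa$. In a given module, its matrix entries are polynomials of bounded degree.

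\begin{lemma}\label{lem:loc}
Let $V$ be a module and let $\epsilon>0$ be small enough. There is $\kappa$ with the following property. Let $t$ be large, let $s_0\in\Sigma$, and put $\Theta=a(t)\exp T$, where $T$ is the Taylor polynomial of $\log\varphi$ of degree $\kappa$ at $s_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $|s-s_0|\le e^{-\epsilon t}$, the element $g_t(s)\Theta(s)^{-1}$ is within $O(e^{-t})$ of the identity.
\item For such $s$, both $g_t'g_t^{-1}$ and $\Theta'\Theta^{-1}$ equal $e^{\rho t}\big(Y(s_0)+O(e^{-\epsilon t})\big)$.
\item If $J\ni s_0$ is an interval of length $\frac12e^{-\epsilon t}$, then $\sup_J\|\Theta v\|\gg e^{\epsilon t}|v|_F$ for all $v\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this range of $s$, the maps $\varphi$ and $\exp T$ and their first derivatives differ by $O(e^{-\kappa\epsilon t})$. By \ref{B1}, the same bound holds for $\theta_\lambda$ when $\lambda>\rho$. Conjugation by $a(t)$ multiplies these errors by at most $e^{Ct}$, with $C$ fixed. So (a) and (b) hold if $\epsilon<\rho-\lambda$ for every weight $\lambda<\rho$, and $\kappa$ is large in terms of $\epsilon$.

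For (c), note that $(\varphi(\cdot)v)^+$ depends only on $v$ modulo $V^F$. By \ref{B2}, its $k$-jet at $s_0$ is an injective linear function on $V/V^F$ for some $k$. Injectivity is an open condition in $s_0$, so one $k$ and one lower bound serve on all of $\Sigma$. The Taylor polynomial of degree $k$ then has supremum $\gg|J|^k|v|_F$ on $J$, and the remainder is $O(|J|^{k+1}|v|_F)$. If $\lambda_1$ is the least positive weight, we get $\sup_J\|g_tv\|\gg e^{(\lambda_1-k\epsilon)t}|v|_F$. Take $\epsilon\le\lambda_1/(k+1)$ and use (a).
\end{proof}

We always take $\epsilon<\rho/2$.

\begin{corollary}\label{cor:inv}
Let $s\in\Sigma$ and $t_i\to\infty$. Let $J_i\ni s$ be intervals with $|J_i|\le e^{-\epsilon t_i}$ and $e^{\rho t_i}|J_i|\to\infty$. Every limit of the normalized parameter measures on $g_{t_i}(J_i)x$ is invariant under $W_s=\exp(\R Y(s))$.
\end{corollary}
\begin{proof}
Fix $r\in\R$. By (b), $g_{t_i}(s'+re^{-\rho t_i})g_{t_i}(s')^{-1}\to\exp(rY(s))$ uniformly, as long as both parameters lie in $J_i$. The shift $re^{-\rho t_i}$ is $o(|J_i|)$.
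\end{proof}

\subsection{Non-divergence}
A subset $\Delta$ of a representation of $H$ has \emph{bounded multiplicity} if $\sup_{h\in H}\#\{v\in\Delta:\|hv\|\le R\}<\infty$ for every $R$.

\begin{proposition}\label{prop:nd}
There are discrete sets $\Delta_0,\dots,\Delta_k$ of nonzero vectors in representations of $H$, with $k$ as in Lemma \ref{lem:str}, such that $\Delta_0$ lies in a lattice, the others have bounded multiplicity, and the following holds. Given $\kappa$ and $\beta,\eta>0$, there is a compact set $K$ such that
\[
|\{s\in J:\Theta(s)x\in K\}|\ge(1-\eta)|J|
\]
whenever $\Theta$ is a polynomial arc of degree $\kappa$, $J$ is an interval, and $\sup_J\|\Theta v\|\ge\beta$ for all $v\in\bigcup_j\Delta_j$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:str} it suffices to treat $G'/\Gamma'$ and each rank one factor. The first maps properly to $\SL(N,\R)/\SL(N,\Z)$. For it, let $\Delta_0$ consist of the nonzero integer vectors in $\bigoplus_j\bigwedge^j\R^N$. The assertion is then the non-divergence theorem \cite[Theorem 5.2]{KM} together with Mahler's criterion.

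For $j\ge1$, choose a parabolic subgroup for each cusp of $G_j/\Gamma_j$, and take the wedge of a basis of the Lie algebra of its unipotent radical. Let $\Delta_j$ be the union of the $\Gamma_j$-orbits of these vectors. For a norm invariant under a maximal compact subgroup, the sets $\{g:\|gv\|<R\}$ correspond to horoballs. The complement of their union is compact modulo $\Gamma_j$, and for some $R=R_0<\beta$ they are disjoint for distinct $\pm v$ \cite{GR}. A ball of given radius meets boundedly many disjoint horoballs, by a volume count. Hence $\Delta_j$ has bounded multiplicity.

The components of the sets $\{s\in J:\|\Theta(s)v\|<R_0\}$ are disjoint, and on each the supremum of $\|\Theta v\|$ is $R_0$. By the sublevel estimate for polynomials \cite[Proposition 3.2]{KM}, the proportion of a component where $\|\Theta v\|<\delta$ tends to $0$ uniformly as $\delta\to0$.
\end{proof}

\section{Vectors that stay bounded on long intervals}\label{sec:thin}

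The curve $g_t$ moves a unit distance over a parameter interval of length $e^{-\rho t}$. We now show that a vector from a suitable discrete set is seldom bounded over a much longer interval.

\begin{definition}
Let $\Delta$ be a discrete subset of a module $V$. Let $\mathcal T(\Delta,R,t,\ell)$ be the set of $s\in\Sigma$ for which some $v\in\Delta\setminus V^F$ satisfies $\|g_t(\cdot)v\|\le R$ on an interval of length $e^{\ell-\rho t}$ containing $s$. We say that such a $v$ \emph{traps} $s$.

The set $\Delta$ is \emph{thin} if for each $R$ there is $c>0$ such that
\[
|\mathcal T(\Delta,R,t,\ell)|\le e^{-c\sqrt\ell}\qquad\text{whenever }1/c\le\ell\le ct.
\]
It is \emph{very thin} if this holds with the bound $e^{-c\ell}$.
\end{definition}

Suppose that $v$ traps $s$, that $\ell\le\epsilon t$, and that $s_0\in\Sigma$ is within $\frac12e^{-\epsilon t}$ of $s$. Let $\Theta$ be as in Lemma \ref{lem:loc}. The polynomial $\Theta v$ is bounded on an interval of length $e^{\ell-\rho t}$, so its derivative there is $O(e^{\rho t-\ell})$. By part (b) of that lemma,
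\begin{equation}\label{eq:markov}
\|\Theta(s)v\|\ll1,\qquad\|Y(s_0)\Theta(s)v\|\ll e^{-\ell}.
\end{equation}

\subsection{Lattices}
We need the following case of a theorem of Kleinbock and Margulis.

\begin{theorem}[{\cite[Theorem 4.1 and Proposition 3.2]{KM}}]\label{thm:km}
Let $\mathcal S$ be a poset whose chains have at most $D$ elements, and let $J$ be an interval. For $\Xi\in\mathcal S$, let $\psi_\Xi\ge0$ be a function on $\R$ whose square is a polynomial of degree at most $D'$, with $\sup_J\psi_\Xi\ge1$. Suppose that at each point only finitely many $\psi_\Xi$ are less than $1$.

Let $0<\eta<1$. For every $s\in J$ outside a set of measure $C\eta^\alpha|J|$, there is a chain $\mathcal M\subset\mathcal S$ such that $\psi_\Xi(s)\le1$ for $\Xi\in\mathcal M$, and $\psi_\Xi(s)\ge\eta$ for every $\Xi$ comparable with all members of $\mathcal M$. The constants $C,\alpha>0$ depend only on $D,D'$.
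\end{theorem}

\begin{proposition}\label{prop:lat}
Every lattice $\Lambda$ in a module $V$ is very thin.
\end{proposition}
\begin{proof}
Fix $R$ and put $D=\dim V$. Choose $\epsilon$ as in Lemma \ref{lem:loc} for $\bigoplus_k\bigwedge^kV$, and let $\ell\le\epsilon t$ be large.

\emph{Step 1: trapping vectors make a definite angle with $V^F$.} There is $C$ with $\|g_t(s)v\|\ge\|(\varphi(s)v)^0\|\ge\|v\|-C|v|_F$ for $s\in\Sigma$. Choose $0<\beta\le1/(2C)$ so that $|v|_F\ge\beta\|v\|$ for the finitely many $v\in\Lambda\setminus V^F$ of norm at most $2R$. Then every trapping vector lies in the cone
\[
\mathcal C=\{v\ne0:|v|_F\ge\beta\|v\|\}.
\]

\emph{Step 2: an inequality for subspaces.} For $Z\in\fr f$ define $\partial_Z:\bigwedge^kV\to\bigwedge^{k-1}V\otimes V$ by
\[
\partial_Z(w_1\wedge\dots\wedge w_k)=\sum_j(-1)^{k-j}(w_1\wedge\dots\wedge\widehat{w_j}\wedge\dots\wedge w_k)\otimes Zw_j.
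\]
If $\xi$ is the wedge of a basis of a subspace $\Xi$, then $\partial_Z\xi=0$ exactly when $Z\Xi=0$. We claim that
\begin{equation}\label{eq:key}
|\xi|_F+\|\partial_{Y(s)}(\varphi(s)\xi)^0\|\gg\|\xi\|\qquad\text{if }s\in\Sigma\text{ and }\Xi\cap\mathcal C\ne\emptyset.
\end{equation}
These pairs $(s,\Xi)$ form a compact set, so it suffices to show that the left side is nonzero. If $|\xi|_F=0$, then $\Xi$ is $F$-invariant and $(\varphi(s)\xi)^0=\xi$. Since $\Xi$ meets $\mathcal C$, the kernel of the action of $\fr f$ on $\Xi$ is a proper ideal. It does not contain $Y(s)$, by \ref{B1}. This proves \eqref{eq:key}.

\emph{Step 3: a norm in which trapping vectors are short.} Cover $\Sigma$ by non-overlapping intervals of length $\frac12e^{-\epsilon t}$, each meeting $\Sigma$. Fix one of them, $J$, a point $s_0\in J\cap\Sigma$, and the corresponding $\Theta$. Put $\sigma=e^{-\ell/(D+1)}$ and define
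\[
B:V\to V\oplus V,\qquad Bw=(\sigma w,\ \sigma^{-D}Y(s_0)w).
\]
By \eqref{eq:markov}, there is $C_1$ such that $\|B\Theta(s)v\|<C_1\sigma$ whenever $v$ traps a point $s\in J$.

Let $\mathcal S$ be the poset of $\Lambda$-rational subspaces that meet $\mathcal C$. For $\Xi\in\mathcal S$ of dimension $k$, let $\xi$ be the wedge of a basis of $\Xi\cap\Lambda$, so that $\|\xi\|\gg1$. Put $\psi_\Xi(s)=\|B\Theta(s)\xi\|$. In the decomposition $\bigwedge^k(V\oplus V)=\bigoplus_j\bigwedge^{k-j}V\otimes\bigwedge^jV$, the first two components of a vector $B\zeta$ are $\sigma^k\zeta$ and $\sigma^{k-1-D}\partial_{Y(s_0)}\zeta$. The map $\partial_{Y(s_0)}$ raises all weights by $\rho$, so
\[
\|B\zeta\|\gg\sigma^D\|\zeta\|+\sigma^{-1}\|\partial_{Y(s_0)}\zeta^0\|.
\]
Take $\zeta=\Theta(s)\xi$. Apply Lemma \ref{lem:loc}(c) to the first term and evaluate the second at $s_0$. Since $\sigma^De^{\epsilon t}\ge\sigma^{-1}$, inequality \eqref{eq:key} gives
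\[
\sup_J\psi_\Xi\gg\sigma^De^{\epsilon t}|\xi|_F+\sigma^{-1}\|\partial_{Y(s_0)}(\varphi(s_0)\xi)^0\|\gg\sigma^{-1}.
\]
Thus $\sup_J\psi_\Xi\ge1$ for large $\ell$. The finiteness condition of Theorem \ref{thm:km} holds because $B\Theta(s)$ is injective.

\emph{Step 4: short vectors are rare.} Apply that theorem with $\eta=C_1\sigma$. Let $s$ admit a chain $\mathcal M$, and let $v\in\Lambda\cap\mathcal C$. Let $\Xi_0$ be the largest member of $\mathcal M\cup\{0\}$ not containing $v$, with the convention $\psi_0=1$. Then $\Xi_1=\Xi_0+\R v$ belongs to $\mathcal S$ and is comparable with all of $\mathcal M$. Since $\xi_0\wedge v$ is a nonzero integer multiple of $\xi_1$,
\[
\eta\le\psi_{\Xi_1}(s)\le\psi_{\Xi_0}(s)\,\|B\Theta(s)v\|\le\|B\Theta(s)v\|.
\]
So $s$ is not trapped. Summing over $J$ gives $|\mathcal T(\Lambda,R,t,\ell)|\ll\sigma^\alpha$.
\end{proof}

\subsection{Orbits of the nilradical}

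\begin{proposition}\label{prop:nil}
Let $v\in\bigwedge^j\fr g$ be a vector not fixed by $G$. If $\Gamma v$ is discrete and $Gv=Qv$, then $\Gamma v$ is thin.
\end{proposition}
\begin{proof}
The group $Q$ acts unipotently, so $\mathcal O=Qv$ is a closed subvariety. Let $\tilde Q$ be the universal cover of $Q$, and let $\Gamma_Q\subset\tilde Q$ be the preimage of $Q\cap\Gamma$. The stabilizer $Q_v$ of $v$ in $\tilde Q$ is connected and proper. Hence $\mathcal E=\tilde Q/[\tilde Q,\tilde Q]Q_v$ is a nonzero vector space, and the projection $\pi:\mathcal O\to\mathcal E$ is polynomial.

The fibres of $\pi$ are the orbits of the normal subgroup $[Q,Q]$. So $G$ acts transitively on $\mathcal E$. This action is affine, because it normalizes the translations. Regard $\mathcal E$ as the hyperplane $\mathcal E\times\{1\}$ in the linear representation $\mathcal E\oplus\R$. This is a module, since its dual is a space of polynomial functions on $\mathcal O$.

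By Lemma \ref{lem:str}(a), $\Gamma_Q$ is cocompact. As $\Gamma_Qv$ is discrete, $Q_v\cap\Gamma_Q$ is cocompact in $Q_v$. Thus $[\tilde Q,\tilde Q]Q_v$ is a rational subgroup, and the image of $\Gamma_Q$ in $\mathcal E$ is a lattice \cite[Chapter II]{Rag}. Also $\Gamma_Q$ acts cocompactly on $\mathcal O$, so the discrete set $\Gamma v$ consists of finitely many $\Gamma_Q$-orbits. It follows that $\pi(\Gamma v)$ lies in a finite union of lattices of $\mathcal E\oplus\R$.

By Lemma \ref{lem:fix}, $\pi(\Gamma v)$ contains no $F$-fixed vector. The map $\pi$ is equivariant and takes bounded sets to bounded sets. So if $\gamma v$ traps a point, then $\pi(\gamma v)$ traps it too, with a larger $R$. Now apply Proposition \ref{prop:lat}.
\end{proof}

\subsection{Groups of real rank one}
In rank one, $\Gamma$ need not preserve any lattice. Instead we count vectors at the time when they first become bounded.

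We use the usual sublevel estimate (compare \cite[Lemma 3.3]{KM}): if a vector function $f$ on a bounded interval is bounded in $C^{k+1}$, then
\begin{equation}\label{eq:sub}
\big|\{s:\|f(s)\|\le\delta,\ \textstyle\max_{j\le k}\|f^{(j)}(s)\|\ge c\}\big|\ll\delta^{1/k}.
\end{equation}
Indeed, this set is covered by boundedly many intervals, on each of which one derivative of one coordinate is bounded away from zero.

\begin{proposition}\label{prop:one}
Suppose that $H=F$ has real rank one.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every set of bounded multiplicity is very thin.
\item Every discrete $\Gamma$-invariant subset of a representation of $G$ is thin.
\end{enumerate}
\end{proposition}
\begin{proof}
In rank one, $Y(s)$ belongs to an $\fr{sl}_2$-triple whose semisimple element generates $A$. So for each weight $\lambda<0$, a power of $Y(s)$ maps the weight space $V^\lambda$ bijectively onto $V^{-\lambda}$. With $k=\dim V$, we get uniformly on $\Sigma$
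\begin{equation}\label{eq:sl2}
\|Y(s)w\|\gg\|w^-\|,\qquad\max_{j\le k}\|(Y(s)^jw)^+\|\gg\|w^-\|.
\end{equation}
A \emph{$\tau$-cell} is an interval of $\mathcal D(e^{-\rho\tau})$ that meets $\Sigma$. By Lemma \ref{lem:loc}(b), $g_\tau(s)g_\tau(s')^{-1}$ is bounded for $s,s'$ in one $\tau$-cell. Fix $R$ and a large constant $\tau_0$. Below, $c>0$ may change from line to line.

\emph{Step 1: the entry time.} Let $v$ trap $s$, and put $w_\tau=g_\tau(s)v$. By \eqref{eq:markov} with $s_0=s$, and by \eqref{eq:sl2}, we have $\|w_t^-\|\ll e^{-\ell}$. Let $r$ be the least integer in $[0,t-\tau_0]$ with $\|w_{t-r}^-\|\ge1$.

If there is no such $r$, then $\|v\|$ is bounded, so there are finitely many possible $v$. Each is non-fixed and satisfies $\|(\varphi(s)v)^+\|\le Re^{-ct}$. By \ref{B2} and \eqref{eq:sub}, these points $s$ have measure $O(e^{-ct})$.

Otherwise $r\gg\ell$, and with $\tau=t-r$ and a constant $R'$ we have
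\begin{equation}\label{eq:entry}
\|w_\tau^-\|\ge1,\qquad\|w_\tau^+\|\le Re^{-cr},\qquad\|w_{\tau'}\|\le R'\quad(\tau\le\tau'\le t).
\end{equation}

\emph{Step 2: one vector in one cell.} Fix $r$, $v$, and a $\tau$-cell containing a point where \eqref{eq:entry} holds. Take $s_0\in\Sigma$ in the cell, and put $w(y)=g_\tau(s_0+e^{-\rho\tau}y)v$. By \ref{B1}, $w'=Z(y)w$, where $Z-Y(s_0)\to0$ in $C^k$ as $\tau\to\infty$, uniformly in the cell. So $w$ is bounded in $C^{k+1}$, and $w^{(j)}=Y(s_0)^jw+o(1)$ for $j\le k$.

If $\tau_0$ is large, \eqref{eq:sl2} shows that some derivative of $w^+$ of order at most $k$ is $\gg1$ wherever $\|w^-\|\ge1$. By \eqref{eq:sub}, condition \eqref{eq:entry} holds on a proportion $O(e^{-\alpha r})$ of the cell, for a fixed $\alpha>0$.

For a set of bounded multiplicity, boundedly many $v$ contribute to each cell. Summing over $r\gg\ell$ proves (a).

\emph{Step 3: returns to a compact set.} We claim that there is a compact $K$ such that, for all $\tau\ge0$ and all large integers $b$,
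\begin{equation}\label{eq:ret}
\big|\{s\in\Sigma:g_{\tau+i}(s)x\notin K\text{ for }i=0,1,\dots,b^2\}\big|\le e^{-cb}.
\end{equation}
Put $\tau_j=\tau+jb$, and consider the indices $b/2\le j\le b$. The sets of Proposition \ref{prop:nd} are very thin, by (a) and Proposition \ref{prop:lat}. Discard the points that they trap at some time $\tau_j$, with $R=1$ and $\ell=\rho b$. These have measure $O(be^{-cb})$.

Let $s$ be a remaining point. The $F$-fixed vectors of those sets have norms bounded below. So by Proposition \ref{prop:nd} and Lemma \ref{lem:loc}(a), the map $g_{\tau_j}(\cdot)x$ sends at least half of the $\tau_{j-1}$-cell of $s$ into a fixed compact set $K_0$. Choose $K$ so large that a $\tau_j$-cell with one point sent into $K_0$ is sent entirely into $K$. Let $E_j$ be the union of the $\tau_j$-cells containing a remaining point of the set in \eqref{eq:ret}. Then $|E_j|\le\frac12|E_{j-1}|$, which proves \eqref{eq:ret}.

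\emph{Step 4: proof of \textup{(b)}.} Fix $0<\beta<\min(1,\alpha/2\rho)$. Given $r$, put $\tau=t-r$ and discard the points with no visit to $K$ at the times $\tau+i$, $0\le i\le\beta r$. By \eqref{eq:ret} they have measure at most $e^{-c\sqrt r}$.

For any other point satisfying \eqref{eq:entry}, there is such a time $\tau'$ with $g_{\tau'}(s)x\in K$ and $\|g_{\tau'}(s)v\|\le R'$. Our set is discrete and $\Gamma$-invariant, so this leaves boundedly many $v$ for each $\tau'$-cell. Hence $O(e^{\rho\beta r})$ vectors contribute to each $\tau$-cell. By Step 2, the trapped set has measure
\[
\ll e^{-ct}+\sum_{r\gg\ell}\big(e^{-c\sqrt r}+e^{-\alpha r/2}\big),
\]
which gives (b).
\end{proof}

\section{Ratner's theorem and linearization on short arcs}\label{sec:rat}

Let $\mathcal L$ be the class of closed connected subgroups $L\subset G$ such that $L\cap\Gamma$ is a lattice in $L$, and the $\Ad$-unipotent one-parameter subgroups in $L$ generate a group acting ergodically on $L/L\cap\Gamma$. Let $p_L$ be the wedge of a basis of $\fr l$. The class $\mathcal L$ is countable \cite{Ra1}, and each $\Gamma p_L$ is discrete \cite[Theorem 3.4]{DM}. We use measure classification and linearization in the following combined form.

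\begin{theorem}[see \cite{Ra1}, {\cite[\S2]{MS}}, {\cite[Theorem 4.1]{Sh96}}]\label{thm:rat}
Let $\Theta_i$ be polynomial arcs of a fixed degree, and let $J_i$ be intervals. Suppose that the normalized parameter measures on $\Theta_i(J_i)x$ converge to a probability measure $\mu_\infty$ invariant under an $\Ad$-unipotent one-parameter subgroup $W$. Then one of the following holds.
\begin{enumerate}[label=\textbf{R.\arabic*}]
\item\label{R1} $\mu_\infty=\mu_G$, and almost every $W$-orbit is dense.
\item\label{R2} There is $L\in\mathcal L$, $L\ne G$, such that the points $g\Gamma$ with $\overline{Wg\Gamma}=gL\Gamma$ have positive $\mu_\infty$-measure. Moreover, there are $R$ and $\gamma_i\in\Gamma$ with $\sup_{J_i}\|\Theta_i\gamma_ip_L\|\le R$ for all large $i$.
\end{enumerate}
\end{theorem}

Here $L$ is chosen of least dimension such that $\mu_\infty$ charges the image of $\{g:g^{-1}Wg\subset L\}$. The linearization theorem is then applied to a compact subset of positive measure that avoids the corresponding sets for smaller subgroups.

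Fix a separated sequence $(t_i)$, and ignore finitely many terms. Let $\mathcal P_i=\mathcal D(e^{\sqrt i-\rho t_i})$, and let $J_i(s)$ be its member containing $s$. Let $\lambda_{i,s}$ be the normalized parameter measure on $g_{t_i}(J_i(s))x$.

\begin{proposition}\label{prop:short}
For almost every $s\in\Sigma$, we have $\lambda_{i,s}\to\mu_G$, and $\mu_G$-almost every $W_s$-orbit is dense.
\end{proposition}
\begin{proof}
We have $\sqrt i=o(t_i)$ and $\sum_i\exp(-ci^{1/4})<\infty$. So if $\Delta$ is thin, the Borel--Cantelli lemma gives
\begin{equation}\label{eq:bc}
\inf_{v\in\Delta\setminus V^F}\ \sup_{J_i(s)}\|g_{t_i}v\|\longrightarrow\infty
\end{equation}
for almost every $s\in\Sigma$. The sets $\Delta_j$ of Proposition \ref{prop:nd} are thin, by Propositions \ref{prop:lat} and \ref{prop:one}(a). Take $s$ such that \eqref{eq:bc} holds for them and for every thin set among the $\Gamma p_L$.

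By Lemma \ref{lem:loc}(a), we may replace $g_{t_i}$ on $J_i(s)$ by a polynomial arc. By Proposition \ref{prop:nd} and Corollary \ref{cor:inv}, any limit point $\mu_\infty$ of $\lambda_{i,s}$ is a $W_s$-invariant probability measure. We must exclude \ref{R2}, so suppose that it holds for some $L$.

No vector of $\Gamma p_L$ is $F$-fixed. Otherwise $G$ fixes $p_L$ by Lemma \ref{lem:fix}, so $L$ is normal and contains $W_s$. By \ref{B1} it then contains $F$, and $L=G$ since $L\Gamma$ is closed. Comparing \ref{R2} with \eqref{eq:bc}, we conclude that $\Gamma p_L$ is not thin. We contradict this in three cases.

\emph{Case 1: $H$ has real rank one.} Apply Proposition \ref{prop:one}(b).

\emph{Case 2: the original space is an arithmetic space $G'/\Gamma'$, with base point $e\Gamma'$.} The set $L\Gamma'$ is the orbit closure of $e\Gamma'$ under a unipotent flow. So $L$ is the identity component of the real points of a $\Q$-subgroup \cite[Proposition 3.2]{Sh91}. Hence $\Gamma p_L$ lies in a lattice of $\bigwedge^{\dim L}\fr g'$, and Proposition \ref{prop:lat} applies.

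\emph{Case 3: $H$ has real rank at least two.} Take $\varpi$ and $G'/\Gamma'$ from Lemma \ref{lem:str}, where now $k=0$. Discard the null set of $s$ for which the proposition fails on $G'/\Gamma'$, using Case 2. The arcs in our two spaces have the same image in $G_0/\Gamma_0$, and proper maps send orbit closures onto orbit closures. Therefore the $W_s$-orbit closure of $\mu_\infty$-almost every point maps onto the image of $G/\Gamma$. By \ref{R2} and the countability of $\Gamma_0$, we get $\varpi(L)=\varpi(G)$.

The algebra $\fr g/\fr q$ is reductive. Write it as $\fr s\oplus\fr c$, where $\fr s$ is the sum of the noncompact simple factors. As $\ker\varpi$ is amenable, $\fr l$ projects onto $\fr s$. By the Levi decomposition, the image of $\fr l$ in $\fr g/\fr q$ then contains $\fr s$.

On the other hand, $Y(s)$ is an eigenvector of an inner derivation of $\fr f$ with real eigenvalue $\rho\ne0$. So it projects to $0$ in $\fr c$, and by \ref{B1} so does all of $\fr f$. Thus $LQ$ contains $F$. The set $LQ\Gamma$ is closed, because $G/\Gamma\to G/Q\Gamma$ is proper. Hence $LQ=G$ and $Gp_L=Qp_L$, and Proposition \ref{prop:nil} shows that $\Gamma p_L$ is thin.
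\end{proof}

\section{Conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:core}]
Let $f\in C_c(G/\Gamma)$ and $f_i(s)=f(g_{t_i}(s)x)$. Put $\mathcal Q_i=\mathcal D(e^{-\sqrt i-\rho t_i})$, and define on $[0,1)$
\[
d_i=\mathbb E(f_i\mid\mathcal Q_i)-\mathbb E(f_i\mid\mathcal P_i).
\]
Since the times are separated, there is $C$ such that $\mathcal P_j$ refines $\mathcal Q_i$ whenever $j-i\ge C\sqrt j$. Then $d_i$ is $\mathcal P_j$-measurable, and so it is orthogonal to $d_j$. Hence
\[
\Big\|\frac1M\sum_{i\le M}d_i\Big\|_2^2\ll M^{-1/2}.
\]
This is summable along the cubes, so the averages tend to $0$ almost everywhere along the cubes. As the $d_i$ are uniformly bounded, the same holds along all $M$.

For $s\in\Sigma$, Lemma \ref{lem:loc}(b) and uniform continuity give $f_i(s)-\mathbb E(f_i\mid\mathcal Q_i)(s)\to0$. For almost every $s\in\Sigma$, Proposition \ref{prop:short} gives $\mathbb E(f_i\mid\mathcal P_i)(s)\to\int f\,d\mu_G$. So $\frac1M\sum_{i\le M}f_i(s)\to\int f\,d\mu_G$ almost everywhere on $\Sigma$. Finally, let $f$ run through a countable dense set.
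\end{proof}

We record one observation for the next two proofs. If $p\in P$ and $a(t)pa(-t)\to z$, and if $a(t_i)y$ is equidistributed for $\nu$, then $a(t_i)py$ is equidistributed for $z\nu$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $q=1$. Near any $s_0$, write $\varphi(s)=p(s)\phi(s)\varphi(s_0)$ with $p(s)\in P$ and $\phi(s)\in\exp\fr u$. The group $P$ acts on $V/V^{-0}$, so $\phi$ is nondegenerate wherever $\varphi$ is. By the observation, we may assume that $\varphi$ takes values in $\exp\fr u$.

Zeros of finite order are isolated. So outside a countable set, each $\theta_\lambda$ is either nonzero or flat at $s$. At a nondegenerate point they are not all flat, as one sees by taking $0\ne v\in\Ad(\varphi(s)^{-1})\fr h^-$. Let $\rho(s)$ be the largest $\lambda$ with $\theta_\lambda(s)\ne0$. Up to a null set, $\Omega$ is a countable union of compact sets of such nondegenerate points, with $\rho(s)$ constant on each. Since $\fr h$ is simple, Theorem \ref{thm:core} applies to these sets with $F=H$.

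Now let $q$ be arbitrary, and let $s_0$ be a nondegenerate point. The case of curves used only representations of bounded dimension, and $H$ has finitely many of these. Let $V$ be their sum. Choose $k$ such that the $k$-jet of $(\varphi(\cdot)v)^+$ at $s_0$ is nonzero for all $v\notin V^H$. Put
\[
b=(k+1)^{q+1},\qquad c(r)=\big(r^{b+(k+1)^j}\big)_{1\le j\le q}.
\]
Substituting $c(r)$ sends the monomials of degree at most $k$ to distinct powers of $r$, all with exponent less than $b(k+1)$. It makes the Taylor remainder $O(r^{b(k+1)})$. So the jet of order $b(k+1)$ of $r\mapsto(\varphi(s+c(r))v)^+$ is injective on $V/V^H$ at $(s,r)=(s_0,0)$, and hence at all nearby $(s,r)$.

By the case of curves, the conclusion holds at $s+c(r)$ for every $s$ near $s_0$ and almost every small $r$. By Fubini's theorem, it holds almost everywhere near $s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
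Write $\Psi(s)=u(\varphi(s))$. We use Pengyu Yang's linear stability theorem \cite[Theorem 1.2 and Section 6]{PY}: since $\varphi$ lies in no constraining pencil, no nonzero vector in a representation of $H$ satisfies $\Psi(I)v\subset V^-$.

Call $v$ \emph{bounded} if $\Psi(I)v\subset V^{-0}$. Choose a bounded vector $v_0$ whose stabilizer has least dimension, and let $F$ be the identity component of that stabilizer. Direct sums of bounded vectors are bounded, so $F$ fixes every bounded vector.

\emph{Step 1: moving the curve into a conjugate of $F$.} Let $\mathcal O$ be the $\SL(d,\mathbb C)$-orbit of $v_0$. By \cite[Lemma 1.1]{Ke}, there is an equivariant real polynomial map $\chi$ into another representation that vanishes on $\overline{\mathcal O}\setminus\mathcal O$ but not at $v_0$. Put $w(s)=(\Psi(s)v_0)^0$. Then $a(t)\Psi(s)\chi(v_0)\to\chi(w(s))$. By linear stability and analyticity, $\chi(w(s))\ne0$ for all but finitely many $s$.

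Fix such a point $s_1$ in the interior of $I$, and put $w=w(s_1)$. Then $w\in\mathcal O(\R)$. The orbit $Hv_0$ is open and closed in $\mathcal O(\R)$, so $w\in Hv_0$. Let $F_1\supset A$ be the identity component of the stabilizer of $w$, and let $\fr u'$ be a complement of $\fr u\cap\fr f_1$ in $\fr u$.

Fix a large $t$. Since $a(t)\Psi(s_1)v_0$ is close to $w$, there is $h\in H$ with $hv_0=w$ and $a(t)\Psi(s_1)h^{-1}$ close to the identity. Thus $F_1=hFh^{-1}$. On a compact interval $I_1$ around $s_1$ we can factor analytically
\[
a(t)\Psi(s)h^{-1}=p(s)\exp(X(s))\phi(s),\qquad p(s)\in P,\ X(s)\in\fr u',\ \phi(s)\in\exp(\fr u\cap\fr f_1).
\]
Applying both sides to $w$ gives $\exp(X(s))w\in V^{-0}$. But $\exp(X(s))w-w\in V^+$, so $\exp X(s)$ fixes $w$ and $X(s)=0$. Therefore
\begin{equation}\label{eq:fact}
\Psi(s)=p_1(s)\phi(s)h,\qquad p_1(s)\in P,\quad s\in I_1.
\end{equation}

\emph{Step 2: condition \ref{B2}.} Let $v$ lie in a representation of $H$, and suppose that $(\phi(\cdot)v)^+$ is flat somewhere. By analyticity and \eqref{eq:fact}, $h^{-1}v$ is bounded. So $F_1$ fixes $v$. Now $F_1$ is the identity component of the stabilizer of a vector, so every rational representation of $F_1$ embeds in a representation of $H$ \cite{BHM}. Hence \ref{B2} holds for all rational representations of $F_1$, and in particular for all modules.

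\emph{Step 3: condition \ref{B1}.} We claim that $\phi(I_1)$ lies in no coset of a proper normal algebraic subgroup of $F_1$. Otherwise, let $V$ be the sum of a faithful rational representation of the quotient and its dual. Then $\phi$ acts on $V$ as a constant, so Step 2 gives $V^{-0}=V^{F_1}$. Thus $V^-=0$, and $V^+=0$ by duality. So $V$ is trivial, a contradiction.

The curve $\phi$ lies in the subgroup of $F_1$ generated by unipotent one-parameter subgroups. Since $A\subset F_1$, it also lies in $[F_1,F_1]$. By the claim, both groups equal $F_1$. Being perfect, $\fr f_1$ has finitely many maximal ideals, and they are algebraic. For the flow \eqref{eq:mat}, $\fr u$ is a single weight space, so $Y=\phi'\phi^{-1}$. By the claim and analyticity, $Y(s)$ lies in a maximal ideal for only finitely many $s\in I_1$.

\emph{Step 4: the limit.} By Theorem \ref{thm:core}, $a(t_i)\phi(s)hx$ is equidistributed for $h\nu$, for almost every $s\in I_1$. (If $d=2$, then $F_1=H$, as that theorem requires.) Put $h(s)=\lim a(t)p_1(s)a(-t)h$. By \eqref{eq:fact}, $a(t_i)\Psi(s)x$ is equidistributed for $h(s)\nu$. Since $a(t)\phi(s)hx\in h\overline{Fx}$ for all $t$, the set of limit points is $h(s)\overline{Fx}$. Countably many intervals $I_1$ cover all but finitely many points of $I$.
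\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dir}]
By Proposition \ref{prop:geom} below, $u\circ\varphi$ is nondegenerate almost everywhere. Apply Theorem \ref{thm:main} on $\SL(d,\R)/\SL(d,\Z)$ with $t_i=\log N_i$. The set $K_\mu$ is open, contains $\Z^d$, and has null boundary. So the density in question is $\mu_G(K_\mu)>0$.
\end{proof}

\appendix
\section{Relation between nondegeneracy and the geometric conditions}

We work in the setting \eqref{eq:mat}. Let $p_E$ be the wedge of a basis of a subspace $E\subset\R^d$. The highest weight occurring in $u(\Phi)p_E$ is
\begin{equation}\label{eq:wt}
d\cdot\dim[\I_m,\Phi]E-m\dim E.
\end{equation}

\begin{proposition}\label{prop:geom}
For a smooth map $\varphi:\Omega\to\M(m\times n,\R)$, the map $u\circ\varphi$ is degenerate at $s$ if and only if $\varphi$ has infinite contact at $s$ with a weakly constraining pencil or a flag subvariety.
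\end{proposition}
\begin{proof}
Each of these sets lies in $\{\Phi:(u(\Phi)v)^+=0\}$ for a non-fixed $v$. For a pencil take $v=p_E$, by \eqref{eq:wt}. For a flag subvariety the defining condition is $u(\Phi)\in PFh^{-1}$, and we take $v=hp_F\in\bigwedge^{\dim F}\fr h$. This proves one direction.

For the converse, first let $\varphi$ be a degenerate analytic curve in no constraining pencil. The group $F$ of Theorem \ref{thm:pencil} is then proper and perfect. If it preserves a subspace $0\ne E\subsetneq\R^d$, it fixes $p_E$. By \eqref{eq:fact}, \eqref{eq:wt} and analyticity, the curve then lies in a weakly constraining pencil. Otherwise $F$ is irreducible, hence semisimple, and \eqref{eq:fact} places the curve in a flag subvariety.

Now let $\varphi$ be smooth, with $(u(\varphi(\cdot))v)^+$ flat at $s$ for a non-fixed $v$. The polynomials $f$ such that $f\circ\varphi$ is flat at $s$ form the kernel of a homomorphism to a ring of real formal power series. This is a real prime ideal. By the real Nullstellensatz \cite[Theorem 4.1.4]{BCR}, it is the ideal of an irreducible real algebraic set $Z$, and $(u(\Phi)v)^+=0$ on $Z$.

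Near a nonsingular point of $Z$, take an analytic arc whose local algebraic coordinates are algebraically independent functions. This arc is Zariski dense in $Z$ and degenerate. By the previous paragraph, $Z$ lies in one of our sets, and $\varphi$ has infinite contact with that set.
\end{proof}

\begin{proposition}\label{prop:nec}
Let $\varphi:I\to\M(m\times n,\R)$ be analytic.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\varphi$ lies in a constraining pencil, there is a unimodular lattice $x$ such that $a(t)u(\varphi(s))x$ diverges for every $s$.
\item If $u\circ\varphi$ is degenerate, there are $G/\Gamma$ and $x$, with $Hx$ dense, such that the conclusion of Theorem \ref{thm:main} fails for every $s$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Choose $x$ so that $E$ is rational for it. Then use \eqref{eq:wt} and Mahler's criterion.

(b) Take $v\ne0$ in a nontrivial irreducible representation $V$ with $u(\varphi(I))v\subset V^{-0}$. Let $V_\Z$ be an $\SL(d,\Z)$-invariant lattice, and scale $v$ so that it is not rational. Put $G=V\rtimes H$, $\Gamma=V_\Z\rtimes\SL(d,\Z)$ and $x=v\Gamma$.

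The stabilizer of $x$ in $H$ is $\{\gamma\in\SL(d,\Z):\gamma v-v\in V_\Z\}$. It has infinite index in $\SL(d,\Z)$, since $v$ is irrational and $V^H=0$. As $H$ is a maximal connected subgroup of $G$, Ratner's theorem shows that $Hx$ is dense. But $a(t)u(\varphi(s))x$ accumulates only on the translate of the closed null set $H\Gamma/\Gamma$ by $(u(\varphi(s))v)^0$.
\end{proof}

Finally, avoiding constraining pencils does not suffice even for the Diophantine conclusion.

\begin{proposition}\label{prop:ex}
Every $\Phi\in\SL(2,\R)$ with no integer entry is $DT$-improvable. In particular, the circle of rotation matrices satisfies \textup{(A.1)} and lies in no constraining pencil, yet all but four of its points are improvable.
\end{proposition}
\begin{proof}
Write the points of $a(t)u(\Phi)\Z^4$ as $(y_1,y_2)=(e^{2t}(\mathbf q+\Phi\mathbf p),e^{-2t}\mathbf p)$. Since $\det\Phi=1$, two such points satisfy
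\[
\mathbf q\wedge\mathbf q'-\mathbf p\wedge\mathbf p'=e^{-4t}\,y_1\wedge y_1'-\omega(y,y'),\qquad\text{where }\omega(y,y')=y_1\wedge\Phi y_2'+\Phi y_2\wedge y_1'.
\]
So $\omega$ takes integer values on every limit lattice of the trajectory.

If $\Phi$ is not improvable, some limit lattice has no nonzero point in $(-1,1)^4$. By Haj\'os' theorem \cite{Haj}, such a lattice has a basis $b_j\in e_{i_j}+\sum_{l<j}\R e_{i_l}$, for some ordering of the standard basis. Let $k$ be the first index for which $e_{i_k}$ and $e_{i_1}$ lie in different summands of $\R^2\oplus\R^2$. The form $\omega$ vanishes on each summand, so $\omega(b_1,b_k)=\omega(e_{i_1},e_{i_k})$. Up to sign this is an entry of $\Phi$, a contradiction.

For the circle, the derivative and the difference of any two distinct points are invertible. The latter excludes constraining pencils, by \cite[Appendix A]{LY}.
\end{proof}

\end{document}
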